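\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Twists and the classifiability of groupoid $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every minimal, topologically principal \'etale groupoid on the Cantor set has an almost one-to-one extension carrying a twist whose $C^*$-algebra is finite. In particular, every nonamenable exact group has a free minimal action whose crossed product is a Kirchberg algebra but, once twisted, is neither purely infinite nor stably finite. The same happens to the Cuntz-Pimsner algebra of a two-fold covering map twisted by one line bundle. We also show that for free minimal actions of infinite, finitely generated groups of subexponential growth, the small boundary property makes the $C^*$-algebra of every twist classifiable.
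\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a second countable, Hausdorff, \'etale groupoid with compact unit space $X$, and let $\Lambda$ be a twist over $\Gamma$, that is, a central extension of $\Gamma$ by $X\times\mathbf{T}$ \cite{Ku}. We write $C^*(\Gamma)$ and $C^*(\Gamma;\Lambda)$ for the associated \emph{reduced} $C^*$-algebras. For the groupoid $\Gamma(X,\sigma)$ of a local homeomorphism $\sigma$, Deaconu, Kumjian and Muhly \cite{DKM} showed that twists correspond to circle bundles $T$ over $X$, and that $C^*(\Gamma;\Lambda_T)$ is a Cuntz-Pimsner algebra $\mathcal{O}_{\mathcal{H}_T}$. They proposed this as a way into the structure and $K$-theory of these algebras.

Suppose that $\Gamma$ is minimal, amenable and topologically principal (points with trivial isotropy are dense). Then, whatever the twist, $C^*(\Gamma;\Lambda)$ is simple and nuclear and satisfies the UCT \cite{BL}. Only one hypothesis of the theorem that classifies $C^*$-algebras by $K$-theory and traces remains, namely absorption of the Jiang-Su algebra $\mathcal{Z}$ (see \cite{CETWW}). Our subject is whether this hypothesis, too, is a property of $\Gamma$ alone. The available regularity criteria for twisted algebras ask that $X$ be finite dimensional, as in \cite{BoL}, or use only bisections over which the twist is trivial, as in \cite{KMP}.

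Our first result is that in the purely infinite case the twist matters, and that no condition inherited by almost one-to-one extensions can prevent this. Theorem \ref{finite}, proved in Section 2, starts from \emph{any} minimal, topologically principal groupoid $G$ on the Cantor set. It produces an almost one-to-one extension $\Gamma$ and twists $\Lambda_k$ for which $M_k(C^*(\Gamma;\Lambda_k))$ is finite. If $C^*(G)$ is purely infinite then so is $C^*(\Gamma)$, while the twisted algebras are neither purely infinite nor stably finite (Corollary \ref{mixed}). This applies to actions of every nonamenable exact group. For free groups and many others, all minimal, amenable, topologically free actions on compact metrizable spaces have Kirchberg crossed products \cite{GGKN}; that theorem thus fails for twists, for each group it covers.

The first simple $C^*$-algebra with a finite and an infinite projection is due to R{\o}rdam \cite{R1}, and Keuppens and Mart\'{\i}nez \cite{KeM} have recently given it a groupoid model. Our obstruction, a nonzero Euler class detected by a system of distinct representatives, is that of Villadsen \cite{V} and R{\o}rdam. The new point is to realize it over a prescribed groupoid, which may be compactly generated and may have arbitrary relations. We do so with infinite products of coboundaries, supported on nested finite sets like the ``toasts'' of \cite{GJKS}. Minimality is obtained by freezing coordinates, as in \cite{LW} and \cite{GK}.

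Our second result goes the other way. Theorem \ref{zstable}, in Section 3, says that if an infinite, finitely generated group of subexponential growth acts freely and minimally with the small boundary property, then \emph{every} twist has a $\mathcal{Z}$-stable $C^*$-algebra. The dimension of $X$ is unrestricted. Without a twist, results of this kind follow from dynamical comparison \cite{Ke,KS}, which is known for polynomial growth \cite{Na} and in finite dimensions \cite{DZ,GL}. Section 2 shows that dynamical comparison need not give comparison in a twisted algebra. We replace it by a flow without cycles, along which the twist costs only a bounded amount on each edge.

Section 4 contains examples, one of which shows that finite generation cannot be dropped. Among finitely generated groups, our two theorems leave open the amenable groups of exponential growth. We have not been able to decide that case.

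\section{Chern Class Calculations}

We regard $C_c(\Gamma;\Lambda)$ as the compactly supported sections of a line bundle $L$ over $\Gamma$. It will not matter whether one's conventions make this the bundle associated to $\Lambda$ or its conjugate. The faithful expectation $E$ onto $C(X)$ satisfies $E(v^*v)(x)=\sum_{s(\gamma)=x}|v(\gamma)|^2$. We write $\precsim$ for Cuntz subequivalence. The first lemma is standard (cf.\ \cite{AD}).

\begin{lemma}\label{support}
If $\Gamma$ is topologically principal and $0\neq a\in C^*(\Gamma;\Lambda)_+$, then $f\precsim a$ for some nonzero $f\in C(X)_+$. If $\Gamma$ is also minimal, then $C^*(\Gamma;\Lambda)$ is simple.
\end{lemma}

\begin{proof}
Choose $x$ with trivial isotropy and $c=E(a)(x)>0$, and a compactly supported $a'$ within $c/4$ of $a$. If $h:X\to[0,1]$ has $h(x)=1$ and small enough support, then $ha'h=hE(a')h$. So $\|hah-hE(a)h\|<c/2$, and $f=(hE(a)h-c/2)_+$ will do. By minimality, an ideal that meets $C(X)$ nontrivially contains $1$.
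\end{proof}

Our twists will be made from rational functions. Let $P_d$ be the projective space of complex homogeneous polynomials of degree $d$ in two variables. Then $\mathcal{P}=\coprod_{d\geq0}P_d$ is a commutative topological monoid under multiplication.

\begin{lemma}\label{divisor}
Let $p:\Gamma\to\mathcal{P}$ be continuous, and suppose that
\begin{equation}\label{cocycle}
p(\alpha)\,p(\beta)\,p((\alpha\beta)^{-1})=p(\alpha^{-1})\,p(\beta^{-1})\,p(\alpha\beta)
\end{equation}
for all composable $\alpha,\beta$. Then the circle bundle of the line bundle with fibres $\operatorname{Hom}(p(\gamma^{-1}),p(\gamma))$ is a twist over $\Gamma$.
\end{lemma}

\begin{proof}
Identify the circle over $\gamma$ with the nonzero rational functions $f/g$, where $f\in p(\gamma)$ and $g\in p(\gamma^{-1})$, taken modulo positive scalars. By (\ref{cocycle}), multiplication and inversion of rational functions make the bundle a groupoid. Over the units we get the constants, which are central. If $f/g$, $f'/g'$ and $f''/g''$ are local frames near $\alpha$, $\beta$ and $\alpha\beta$, then the product of the first two is $c$ times the third, where $ff'g''=c\,gg'f''$. The scalar $c$ varies continuously, so multiplication is continuous. Inversion is clearly continuous.
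\end{proof}

\begin{lemma}\label{euler}
Let $U\subset X$ be clopen and let $M$ be a nonempty compact space. Let $\gamma_a:M\to\Gamma$, $a\in I$, be continuous maps with a common source map $m:M\to X$. Suppose that every arrow from $m(\lambda)$ into $U$ is one of the $\gamma_a(\lambda)$, and that each compact subset of $\Gamma$ meets only finitely many $\gamma_a(M)$. If
\[
\prod_{a\in F}c_1(\gamma_a^*L)^k\neq0\quad\text{in }H^*(M,\mathbf{Z})
\]
for all finite $F\subset I$, then $1\not\precsim 1_U^{\oplus k}$ in $C^*(\Gamma;\Lambda)$.
\end{lemma}

\begin{proof}
Otherwise there are $v_1,\dots,v_k\in 1_UC_c(\Gamma;\Lambda)$ with $\|\sum v_i^*v_i-1\|<1$. Applying $E$, we see that for each $\lambda$ some $v_i(\gamma_a(\lambda))$ is nonzero. Only a finite set $F$ of indices $a$ can occur. Thus $\bigoplus_{a\in F}(\gamma_a^*L)^{\oplus k}$ has a nowhere vanishing section, and its Euler class is zero.
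\end{proof}

Now let $G$ be a minimal, topologically principal groupoid whose unit space $Y$ is the Cantor set, and let $U\subset Y$ be clopen, nonempty and proper. Points with trivial isotropy are residual, so we may choose two of them, $y_0\notin U$ and $y_1\in U$, with distinct orbits $O_0$ and $O_1$. Enumerate both orbits. We write $(a,b)$ for the arrow from $b$ to $a$ in either of them. For $t\in O_\nu$ fix a compact open bisection containing $(t,y_\nu)$, taking $Y$ itself if $t=y_\nu$. Let $w\mapsto t(w)$ be the homeomorphism that it defines near $y_\nu$. For finite $F\subset O_\nu$ we call $F(w)=\{t(w)\mid t\in F\}$ a \emph{copy} of $F$. Let $K_2\subset K_3\subset\cdots$ be symmetric compact open sets with union $G$.

We shall choose, for $j\geq1$, a clopen neighbourhood $W_j$ of $y_1$ and finite subsets of $O_1$,
\[
y_1\in C_j=S_{j,1}\subset S_{j,2}\subset\cdots\subset S_{j,n_j+1}=D_j,\qquad n_j=|C_j|.
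\]
For $w\in W_j$, call $C_j(w)$ a \emph{core} and $D_j(w)$ a \emph{domain} of level $j$. A \emph{bubble} of level $j$ and centre $w$ is a triple $(j,l,w)$ with $1\leq l\leq n_j$. It is said to contain the points of $S_{j,l}(w)$; distinct bubbles may contain the same points. A set is \emph{$j$-saturated} if it includes every domain of level less than $j$ that it meets. We shall arrange the following.

\begin{enumerate}
\item[(a)] The points $t(w)$, for $t\in D_j$ and $w\in W_j$, are distinct, and each $S_{j,l}(w)$ is $j$-saturated.
\item[(b)] If $j\geq2$ and $l\leq n_j$, an arrow in $K_j$ with source in $S_{j,l}(w)$ has range in $S_{j,l+1}(w)$.
\end{enumerate}

By (a), two domains are nested or disjoint. Hence each finite subset of an orbit lies in a finite $j$-saturated one. A bubble of level $i$ is \emph{frozen at stage $j$} if $j>i$ is least such that its centre lies in a core of level $j$. It is \emph{free} if there is no such $j$. When a bubble is frozen it will receive a \emph{label} in the compact metric space $Q=P_1^{\mathbf{N}}$, subject to one rule.

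\begin{enumerate}
\item[(c)] If $(i,l,t(w))$ is frozen at stage $j$, with $t\in C_j$ and $w\in W_j$, then its label is that of $(i,l,t)$.
\end{enumerate}

Begin with $W_1=U$ and $C_1=D_1=\{y_1\}$, and suppose that the stages before $j$ are complete. Let $F\subset O_\nu$ be finite and $j$-saturated. The sets $t(W_i)$, for $i<j$ and $t\in D_i$, are clopen, and two bisections that share an arrow agree near it. So every small enough clopen neighbourhood $V$ of $y_\nu$ is \emph{adapted} to $F$, in the following sense. The points $t(v)$, for $t\in F$ and $v\in V$, are distinct; each $F(v)$ is $j$-saturated; and $t\mapsto t(v)$ carries the domains, cores and bubbles of level less than $j$ in $F$ onto those in $F(v)$. This map then preserves the property of being frozen at a given stage before $j$ and, by (c), preserves the labels already assigned. Stage $j$ has three steps.

First choose a finite $j$-saturated $F_j\subset O_0$ containing $y_0$, the first $j$ points of $O_0$ and all earlier $F_i$. Let $V_j$ be adapted to $F_j$ and of diameter less than $1/j$. Let $\mathcal{B}_j$ be the finite set of bubbles of level less than $j$ in $F_j$ that are not yet frozen. For each $\lambda$ in a finite $1/j$-dense subset of $Q^{\mathcal{B}_j}$ choose a point $v_\lambda\in V_j\cap O_1$, using a different point for each $\lambda$.

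Next choose a finite $j$-saturated $C_j\subset O_1$ containing $C_{j-1}$, the first $j$ points of $O_1$ and the disjoint sets $F_j(v_\lambda)$. Choose finite $j$-saturated sets $S_{j,2},\dots,S_{j,n_j+1}$ in turn so that (b) holds for $w=y_1$. If $W_j$ is adapted to $D_j$ and small enough, then (a) holds, and so does (b), since $K_j$ is a finite union of compact open bisections. As $O_0\cap O_1=\emptyset$, we may also suppose that no $D_j(w)$ meets $F_j$.

Finally we label the bubbles in $C_j$ that are frozen at stage $j$. The copy in $F_j(v_\lambda)$ of $\beta\in\mathcal{B}_j$ receives the label $\lambda(\beta)$, and the others receive any label. Rule (c) then determines the labels in the other cores $C_j(w)$. This completes the construction.

Every bubble in $O_1$ is frozen, because the $C_j$ exhaust $O_1$. No domain of level $j$ or more meets $F_j$. So each point of $O_0$ lies in finitely many bubbles, $y_0$ lies in none, and the set $\mathcal{B}$ of free bubbles in $O_0$ is the increasing union of the $\mathcal{B}_j$. Put $M=Q^{\mathcal{B}}$.

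For a bubble $\beta$ with label $(q_1,q_2,\dots)$ write $\beta_k=q_1\cdots q_k\in P_k$. For $a,b\in O_1$ set
\[
p_k(a,b)=\prod\{\beta_k\mid\beta\text{ contains $a$ but not $b$}\}.
\]
Each $\lambda\in M$ completes the labelling of $O_0$, and the same formula then defines $p_k^\lambda(a,b)$ for $a,b\in O_0$.

\begin{lemma}\label{bubbles}
The following hold for every $k$.
\begin{enumerate}
\item The product $p_k(a,b)$ is finite, and its degree is bounded when $(a,b)$ stays in a compact subset of $G$.
\item $p_k(a,b)\,p_k(b,c)\,p_k(c,a)=p_k(b,a)\,p_k(c,b)\,p_k(a,c)$.
\item If $a,b\in C_j$ and $w\in W_j\cap O_1$, then $p_k(a(w),b(w))=p_k(a,b)$.
\item For each $\lambda\in M$ there are $v_j\in O_1$, independent of $k$, such that $v_j\to y_0$ and $p_k(a(v_j),b(v_j))\to p_k^\lambda(a,b)$ for all $a,b\in O_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(a,b)\in K_m$. At most $2(n_1+\cdots+n_{m-1})$ bubbles of level less than $m$ separate $a$ from $b$. Among the remaining bubbles that do so, let $(j,l,w)$ have least level, and say that it contains $a$. By (b) we have $b\in S_{j,l+1}(w)$, and $a\notin S_{j,l-1}(w)$ if $l>1$. So no other bubble of level $j$ separates $a$ from $b$. Both points lie in $D_j(w)$, so by (a) no bubble of higher level does either.

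(2) A bubble containing exactly one or two of $a,b,c$ contributes once to each side. No other bubble contributes.

(3) No bubble of level $j$ or more separates two points of $C_j(w)$. Those of lower level that meet $C_j(w)$ are the copies of those in $C_j$, and have the same labels.

(4) Take $v_j=v_{\lambda_j}$, where $\lambda_j$ was used at stage $j$ and is within $1/j$ of $\lambda|_{\mathcal{B}_j}$. If $a,b\in F_j$, then $a(v_j)$ and $b(v_j)$ lie in $C_j$. The bubbles separating them are therefore the copies of the finitely many bubbles separating $a$ from $b$. The labels of these copies converge to the required ones.
\end{proof}

Write $G_y=s^{-1}(y)$, and let $By$ be the arrow with source $y$ in a bisection $B$. Consider the pairs $(y,p)$, where $y\in Y$ and $p$ is a sequence of maps $p_k:G_y\times G_y\to\mathcal{P}$. Give the set of these pairs the weakest topology in which $y$ and all the $p_k(By,B'y)$ are continuous. Here $B$ and $B'$ are compact open bisections, and the latter function is defined where $y\in s(B)\cap s(B')$. This space is metrizable, and $G$ acts on it by translation. For $y\in O_1$ the range map identifies $G_y$ with $O_1$, so the functions $p_k$ above give a point $x(y)$ of this space. Let $X$ be the closure of the orbit $x(O_1)$, let $\pi:X\to Y$ be the projection, and let $\Gamma=G\ltimes X$.

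By Lemma \ref{bubbles}(1), $X$ is compact. If $y,a,b\in C_j$, then the points of $O_1$ near $y$ are of the form $y(w)$, and the arrows near $(a,y)$ and $(b,y)$ send them to $a(w)$ and $b(w)$. So (3) shows that $x$ is continuous on $O_1$, whence $\pi^{-1}(y)=\{x(y)\}$ for $y\in O_1$. Thus $\pi$ is \emph{almost one-to-one}: the points that are alone in their fibres are dense in $X$. A nonempty closed invariant subset of $X$ projects onto $Y$, so it contains $x(O_1)$. Hence $\Gamma$ is minimal, and it is clearly topologically principal.

The map $(g,(y,p))\mapsto p_k(g,y)$ is continuous on $\Gamma$. It satisfies (\ref{cocycle}) over $x(O_1)$ by Lemma \ref{bubbles}(2), and so everywhere by density. Let $\Lambda_k$ be the twist given by Lemma \ref{divisor}.

\begin{lemma}\label{nosub}
In $C^*(\Gamma;\Lambda_k)$ we have $1\not\precsim 1_{\pi^{-1}(U)}^{\oplus k}$.
\end{lemma}

\begin{proof}
By Lemma \ref{bubbles}(4), $m(\lambda)=(y_0,p^\lambda)$ defines a continuous map $M\to X$. We apply Lemma \ref{euler} to the maps $\gamma_a(\lambda)=((a,y_0),m(\lambda))$, $a\in U\cap O_0$. The space $M$ is a product of two-spheres indexed by $\mathcal{B}\times\mathbf{N}$. Let $\xi_{\beta,i}\in H^2(M,\mathbf{Z})$ be the Chern classes of their tautological bundles. No bubble contains $y_0$, so $p_k^\lambda(y_0,a)=1$, and the frozen labels do not depend on $\lambda$. Up to a sign that is the same for all $a$, we therefore have
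\[
c_1(\gamma_a^*L)=\sum_{\beta\in\mathcal{B},\ \beta\text{ contains }a}\ \sum_{i=1}^k\xi_{\beta,i}.
\]

Each $a\in U\cap O_0$ lies in a core of level $1$, and in only finitely many cores. Let $C_j(w)$ be the one of highest level. By (a), $w$ lies in no core of higher level. So the $|C_j|$ bubbles $(j,l,w)$ are free, and each contains all of $C_j(w)$. Matching them with the points of $C_j(w)$, we obtain distinct bubbles $\beta(a)\in\mathcal{B}$ such that $\beta(a)$ contains $a$.

Now expand $\prod_{a\in F}c_1(\gamma_a^*L)^k$ for a finite set $F$. All terms have the same sign, and the square-free monomial $\prod_{a\in F}\prod_{i\leq k}\xi_{\beta(a),i}$ is among them. The square-free monomials are linearly independent and the others vanish, so the product is nonzero.
\end{proof}

\begin{theorem}\label{finite}
Let $G$ be a minimal, topologically principal groupoid whose unit space $Y$ is the Cantor set. There are a compact metrizable minimal $G$-space $X$, almost one-to-one over $Y$, and twists $\Lambda_1,\Lambda_2,\dots$ over $\Gamma=G\ltimes X$, such that $M_k(C^*(\Gamma;\Lambda_k))$ is simple and finite for every $k$.
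\end{theorem}

\begin{proof}
Apply the construction to the product of $G$ with the full equivalence relation on $\{0,1\}$, taking $U=Y\times\{0\}$. The twisted algebras are simple by Lemma \ref{support}. In a simple $C^*$-algebra an infinite projection dominates every projection \cite{Cu}. So $1_{\pi^{-1}(U)}^{\oplus k}$ is finite by Lemma \ref{nosub}. Now let $X=\pi^{-1}(U)$, and restrict the groupoid and the twists to $X$.
\end{proof}

\begin{corollary}\label{mixed}
Suppose in addition that $C^*(G)$ is purely infinite. Then $C^*(\Gamma)$ is purely infinite, whereas no $C^*(\Gamma;\Lambda_k)$ is purely infinite, stably finite or $\mathcal{Z}$-stable. The twisted algebras fall into infinitely many isomorphism classes. If $G$ is amenable, then all these algebras are nuclear and satisfy the UCT.
\end{corollary}

\begin{proof}
Since $\pi$ is closed and almost one-to-one, each nonempty open subset of $X$ contains $\pi^{-1}(V)$ for some nonempty clopen $V$. The projection $1_V$ is infinite in $C^*(G)\subset C^*(\Gamma)$. So $C^*(\Gamma)$ is purely infinite by Lemma \ref{support}.

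The algebra $A_k=C^*(\Gamma;\Lambda_k)$ is finite. If it were stably finite it would have a quasitrace \cite{BH}. This would restrict to an invariant probability measure on $X$, since $\Lambda_k$ is locally trivial. The image of that measure in $Y$ would give a trace on $C^*(G)$, which is impossible. A simple unital $\mathcal{Z}$-stable algebra is stably finite or purely infinite \cite{GJS}, so $A_k$ is not $\mathcal{Z}$-stable. The least $n$ for which $M_n(A_k)$ is infinite exceeds $k$, so this invariant takes infinitely many values. Amenability passes from $G$ to $\Gamma$, and the UCT then follows from \cite{BL}.
\end{proof}

\section{$\mathcal{Z}$-stable Algebras}

In this section $H$ is an infinite group of subexponential growth, generated by a finite symmetric set $S$ containing $1$. It acts freely and minimally on a compact metrizable space $X$. We fix a twist $\Lambda$ over $\Gamma=H\ltimes X$ and put $A=C^*(\Gamma;\Lambda)$. For $g\in H$, the restriction of $L$ to $\{g\}\times X$ is a line bundle $L_g$ over $X$. Its sections $z$ are elements of $A$, with $z^*z=|z|^2$ and $zz^*=|z|^2\circ g^{-1}$. The letter $\mu$ ranges over the invariant probability measures on $X$.

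For open $U\subset X$ let $[U]$ be the Cuntz class in $A$ of a positive function that is nonzero exactly on $U$. Let $\mathcal{L}$ be the set of bounded lower semicontinuous functions $X\to\{0,1,2,\dots\}$, and for $f\in\mathcal{L}$ put $[f]=\sum_{i\geq1}[\{f\geq i\}]$. The point of the next lemma is that the cost of translating $f$ does not grow with $f$.

\begin{lemma}\label{cross}
The map $f\mapsto[f]$ is additive and preserves order. If $L_g$ has $d+1$ sections over $\{f>0\}$ with no common zero, then
\[
[f]\leq[(f+d\,1_{\{f>0\}})\circ g^{-1}].
\]
\end{lemma}

\begin{proof}
We use the facts that $z^*z\sim zz^*$ and that a positive matrix is Cuntz below its diagonal. Let $a,b\geq0$ be nonzero exactly on $U$ and $V$, and put $(c,s)=(a,b)/\sqrt{a^2+b^2}$ on $U\cup V$. The matrices
\[
\begin{pmatrix}ca&sb\\-sa&cb\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}c(a+b)&-sab\\s(a+b)&cab\end{pmatrix}
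\]
give the two inequalities in $[U]+[V]=[U\cup V]+[U\cap V]$. Repeated use of this identity proves additivity. That order is preserved is clear.

Let $m=\max f$, and let $\sigma_0,\dots,\sigma_d$ be the sections. For $1\leq i\leq m$ take the column of length $m+d$ that has these sections in positions $i,\dots,i+d$ and zeros elsewhere. The columns are pointwise independent, since multiplication by a nonzero polynomial is injective. Orthonormalize them in order, and multiply the $i$th by a continuous $f_i\geq0$ that is nonzero exactly on $\{f\geq i\}$. This gives a matrix $z$ over $A$ with $z^*z=\operatorname{diag}(f_i^2)$. Its $j$th row vanishes off $\{f\geq\max(1,j-d)\}$, and the inequality follows.
\end{proof}

A \emph{flow} $\varphi$ is a finite family of elements $g_e\in H$ and functions $\varphi_e\in C(X)_+$. We think of $\varphi_e(x)$ as an amount sent from $x$ to $g_ex$, and set
\[
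\dv\varphi=\sum_e(\varphi_e-\varphi_e\circ g_e^{-1}).
\]
The growth hypothesis enters only through amenability and the following lemma.

\begin{lemma}\label{acyclic}
Given a flow $\varphi$, there are $u\in C(X)$ and a flow $\psi$, with $\psi_e\leq\varphi_e$, such that $\dv\psi\geq\dv\varphi-\frac12$ and such that $u(g_ex)<u(x)-1$ whenever $\psi_e(x)>0$.
\end{lemma}

\begin{proof}
Let $h:\mathbf{R}\to[0,1]$ be $1$ on $(-\infty,1]$, $0$ on $[2,\infty)$ and affine in between. For real $u\in C(X)$ define a flow by $r^u_e=\varphi_e\,h(u-u\circ g_e)$, and put $C=\sum\|\varphi_e\|$. The map $u\mapsto2Cu+\dv r^u$ preserves order, and adding a constant $c$ to $u$ adds $2Cc$ to its value. Divided by $2C+\delta$, where $\delta>0$, it is therefore a strict contraction. The fixed point $u$ satisfies
\[
v:=\delta u=\dv r^u,\qquad |v|\leq C.
\]
It suffices to show that $v\leq\frac12$ when $\delta$ is small, for then $\psi=\varphi-r^u$ has the required properties.

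Suppose that $v(x)>\frac12$. For $\theta,\eta>0$ put $w(g)=\exp(\theta v(gx)-\eta|g|)$, where $|g|$ is word length. This is summable over $H$, because $Z=\sum e^{-\eta|g|}$ is finite. Let $\ell=\max|g_e|$. Where $r_e^u>0$ we have $v-v\circ g_e<2\delta$. Hence
\[
\sum_gw(g)v(gx)=\sum_{e,g}r_e^u(gx)\bigl(w(g)-w(g_eg)\bigr)\leq C(2\theta\delta+\eta\ell)\sum_gw(g).
\]
On the other hand $w(1)>e^{\theta/2}$, so the $g$ with $v(gx)\leq\frac14$ carry at most the fraction $Ze^{-\theta/4}$ of the total weight. Fix $\eta$ with $C\eta\ell<\frac1{16}$. Then fix $\theta$, depending only on $C$ and $Z$, so large that the weighted mean of $v$ must exceed $\frac18$. If $2C\theta\delta<\frac1{16}$ we have a contradiction.
\end{proof}

\begin{lemma}\label{transport}
Let $\varphi$ be a flow, and suppose that each $L_{g_e}$ has $d+1$ sections with no common zero over $U_e=\{\varphi_e>0\}$. Put $n=\sum_e(1_{U_e}+1_{g_eU_e})$. If $a,b\in\mathcal{L}$ and
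\[
a+2(d+1)n\leq b+\dv\varphi\quad\text{on }\{a>0\}\cup\bigcup_eg_eU_e,
\]
then $[a]\leq[b]$.
\end{lemma}

\begin{proof}
Take $u$ and $\psi$ from Lemma \ref{acyclic}. For $t\in\mathbf{Z}$ let $\psi_{e,t}=\psi_e\,(1-|2u-t|)_+$. Then $\sum_t\psi_{e,t}=\psi_e$, only finitely many $t$ occur, and at most two terms are nonzero at any point. Start with $m=a$, run through these $t$ in decreasing order, and at time $t$ replace $m$ by
\[
\Bigl(m-\sum_e\lfloor\psi_{e,t}\rfloor\Bigr)_++\sum_e\bigl(\lceil\psi_{e,t}\rceil+d\,1_{\{\psi_{e,t}>0\}}\bigr)\circ g_e^{-1}.
\]
Each summand lies in $\mathcal{L}$, and $m$ is at most the first summand plus $\sum_e\lceil\psi_{e,t}\rceil$. So by Lemma \ref{cross} the class $[m]$ never decreases.

At a point $x$, additions occur only at times $t>2u(x)+1$ and subtractions only at times $t<2u(x)+1$. Thus all additions come first. They total at most $\sum_e\bigl(\psi_e(g_e^{-1}x)+2(d+1)1_{g_eU_e}(x)\bigr)$. The subtractions total at least $\sum_e\bigl(\psi_e(x)-2\cdot1_{U_e}(x)\bigr)$. The final function therefore satisfies
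\[
m\leq\bigl(a+2(d+1)n-\dv\psi\bigr)_+ .
\]
So $m\leq b+\frac12$ on the set in the statement, and $m=0$ off it. Since $m$ and $b$ take integer values, $m\leq b$.
\end{proof}

From now on we assume the \emph{small boundary property}: $X$ has a basis of open sets whose boundaries are null for every $\mu$. A \emph{castle} consists of finitely many open \emph{bases} $V_k$ and finite \emph{shapes} $F_k\subset H$ such that the \emph{levels} $gV_k$, $g\in F_k$, are pairwise disjoint. We may suppose that $1\in F_k$. Call the level $gV_k$ \emph{$N$-deep} if $S^Ng\subset F_k$.

Kerr and Szab\'o \cite[Theorem 3.13]{KS} show that a free action of an infinite amenable group with the small boundary property has castles with arbitrarily invariant shapes that cover all but an arbitrarily small measure, uniformly in $\mu$. So for any $N$ and $\eta>0$ there is a castle whose $N$-deep levels have total measure greater than $1-\eta$ for all $\mu$. Keeping the shapes and discarding a set that is null for all $\mu$, we can cut the bases into pieces as small as we like. We may thus assume that each $L_g$, $g\in F_k$, is trivial over $V_k$. Since the set of all $\mu$ is compact, the estimate persists when the $V_k$ are replaced by suitable open $V_k'$ with $\overline{V_k'}\subset V_k$.

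\begin{lemma}\label{small}
For each nonempty open $B\subset X$ there is $\eta>0$ such that $[R]\leq[B]$ whenever $R$ is open and $\sup_\mu\mu(\overline{R})<\eta$.
\end{lemma}

\begin{proof}
Choose $d$ so that each $L_s$, $s\in S$, has $d+1$ global sections with no common zero, and put $q=1+4(d+1)(|S|+1)$. Choose a nonempty open $B'$ with $\overline{B'}\subset B$. By minimality $\beta=\inf_\mu\mu(B')>0$. We show that $\eta=\beta/(4q+2)$ will do.

Take a castle as above with $N=1$, in which every level that meets $B'$ lies in $B$. Let $c_k$ be the number of levels over $V_k$ that lie in $B$, and let $b=\sum c_k1_{V_k}$. Then $[b]\leq[B]$, by Lemma \ref{cross} with $d=0$. Let $K$ be the union of $\overline{R}$ and the complement of the $1$-deep levels over the $V_k'$. It is closed, and $\sup_\mu\mu(K)<2\eta$. So there are continuous $h,h':X\to[0,1]$ with $h=1$ on $K$, $h'=1$ on the support of $h$, and $\mu(h')<2\eta$ for all $\mu$. Choose also continuous $\theta,\theta':X\to[0,1]$, supported in $\bigcup V_k$, with $\theta=1$ on $\bigcup V_k'$ and $\theta'=1$ on the support of $\theta$. Put
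\[
w(v)=\theta'(v)\sum_{g\in F_k}h'(gv)\quad(v\in V_k),\qquad f=q(h+w)-\theta b,
\]
where $w=0$ off the bases. Then $\mu(w)<2\eta$ and $\mu(\theta b)>\beta-\eta$, so $\mu(f)<-\eta$ for all $\mu$. Hence some F{\o}lner average of $f$ is negative everywhere. The difference between $f$ and this average is a sum of terms $f'-f'\circ s^{-1}$ with $s\in S$. Since $S$ is symmetric, it follows that $f\leq\dv\varphi^0$ for a flow $\varphi^0$ indexed by $S$.

We now move this flow onto a sparse set of edges. For $x=gv$ with $g\in F_k$ and $v\in V_k$, write $\bar x=v$ and $\vartheta(x)=\theta(v)$. Off the castle put $\vartheta=0$. Let $P$ be the positive operator on $C(X)$ that acts along each orbit by
\[
P\delta_x=(1-\vartheta(x))\delta_x+\vartheta(x)\delta_{\bar x}.
\]
Let $y=sx$ with $s\in S$. If $x$ and $y$ lie in the castle and $\bar x=\bar y$, then
\[
P(\delta_x-\delta_y)=(1-\vartheta(x))(\delta_x-\delta_y),
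\]
and this vanishes unless $x,y\in K$. In every other case $x,y\in K$, and
\[
P(\delta_x-\delta_y)=(\delta_x-\delta_y)+\vartheta(x)(\delta_{\bar x}-\delta_x)+\vartheta(y)(\delta_y-\delta_{\bar y}).
\]
These formulae exhibit $P(\dv\varphi^0)$ as the divergence of a flow, which is continuous because $\vartheta$ has compact support within each level. Add to it the flow that sends $q\vartheta(x)h(x)$ from $x$ to $\bar x$, whose divergence is $q(h-Ph)=f-Pf$. The sum $\varphi$ satisfies
\[
\dv\varphi=P(\dv\varphi^0)+f-Pf\geq f,\qquad\text{so}\qquad b+\dv\varphi\geq q(h+w).
\]

The flow $\varphi$ has one component for each $s\in S$, and this joins points of $K$. It also has two components for each $k$ and each $g\in F_k\setminus\{1\}$. These join $v$ to $gv$, one in each direction, and only where $\theta(v)h(gv)>0$. The bundles over them are trivial. Every edge of $\varphi$ ends in $K$ or in a base. In the notation of Lemma \ref{transport}, we have $n\leq2|S|+2$ off the bases and $n\leq2|S|h+2w$ on them. Thus $1_R+2(d+1)n\leq q(h+w)$ on $K$ and on the bases. Lemma \ref{transport} gives $[R]\leq[b]\leq[B]$.
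\end{proof}

What remains follows the outline of \cite[Theorem 12.4]{Ke}. We use the criterion of Hirshberg and Orovitz \cite[Theorem 4.1]{HO}. A simple, separable, unital, nuclear $A\neq\mathbf{C}$ is $\mathcal{Z}$-stable if, for each $n$ and each nonzero $a\in A_+$, there are completely positive contractive order zero maps $\Phi:M_n\to A$ with $1-\Phi(1)\precsim a$ that commute as nearly as we like with any given finite subset of $A$, uniformly on the unit ball of $M_n$.

\begin{theorem}\label{zstable}
Let an infinite, finitely generated group $H$ of subexponential growth act freely and minimally on a compact metrizable space $X$, with the small boundary property. Then $C^*(H\ltimes X;\Lambda)$ is $\mathcal{Z}$-stable for every twist $\Lambda$.
\end{theorem}

\begin{proof}
Fix $n$, $a$ and $\varepsilon>0$. The sections of the $L_s$, $s\in S$, generate $A$, so it is enough to treat a finite set $\mathcal{F}$ of such sections, each of norm at most one. By Lemma \ref{support} there is a nonempty open $B$ with $[B]\leq[a]$. Take $\eta$ from Lemma \ref{small}.

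Let $N>1/\varepsilon$. Choose a castle whose $N$-deep levels over the $V_k'$ have measure greater than $1-\eta/3$ for all $\mu$, and sections $u_g$ of $L_g$ of modulus one over $V_k$. If $z\in\mathcal{F}$ is a section of $L_s$ and $g,sg\in F_k$, then $\zeta_{z,g}=u_{sg}^*zu_g$ is a function on $V_k$. After cutting the bases further, we may assume that each of these functions is within $\varepsilon$ of a constant. Put $\chi_k(g)=\frac1N\max\{i\leq N\mid S^ig\subset F_k\}$. For contractions $x_k$ in the hereditary subalgebras $A_k$ generated by $C_0(V_k)$, set
\[
\Theta(x)=\sum_k\sum_{g\in F_k}\chi_k(g)\,u_gx_ku_g^*.
\]
Since $\chi_k(g)=0$ unless $Sg\subset F_k$, we have
\[
[z,\Theta(x)]=\sum_k\sum_{g,sg\in F_k}u_{sg}\bigl(\chi_k(g)\zeta_{z,g}x_k-\chi_k(sg)x_k\zeta_{z,g}\bigr)u_g^*.
\]
The terms have orthogonal supports and orthogonal ranges, so the norm of the sum is at most $3\varepsilon$.

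Now take a second castle, with large shapes and small complement, over whose bases the bundles are again trivial. Make its levels so small that any level meeting $V_k'$ lies in $V_k$. In each of its towers, and for each $k$, group the levels that lie in $V_k$ into $n$-tuples, leaving fewer than $n$ over. A tuple $g_1,\dots,g_n$ gives an order zero map $e_{ij}\mapsto u'_{g_i}\theta u'^*_{g_j}$ into $A_k$. Here the $u'_g$ are trivializing sections, and $0\leq\theta\leq1$ is supported in the base of the tower and equals $1$ on a large open part of it. Summing over the tuples gives contractive order zero maps $\varphi_k:M_n\to A_k$ with $\varphi_k(1)\in C_0(V_k)$. Each $\varphi_k(1)$ equals $1$ on an open set that misses as little of $V_k'$ as we like, uniformly in $\mu$.

Then $\Phi=\Theta\circ(\varphi_k)_k$ is a contractive order zero map that commutes with $\mathcal{F}$ to within $3\varepsilon$. The function $\Phi(1)\in C(X)$ equals $1$ on an open set of measure at least $1-2\eta/3$ for all $\mu$. So $1-\Phi(1)\precsim a$ by Lemma \ref{small}.
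\end{proof}

\section{Examples}

We close with four examples. The first and third belong to the setting of \cite{DKM}.

\bigskip

\noindent\textbf{Example 1} Let $G=\Gamma(Y,\tau)$, where $\tau$ is the one-sided shift on $Y=\{0,1\}^{\mathbf{N}}$, so that $C^*(G)=\mathcal{O}_2$. Let $\pi:X\to Y$ be given by Theorem \ref{finite}, and define
\[
\sigma(x)=(\tau\pi(x),-1,\pi(x))\cdot x.
\]
Then $X$ is the union of two disjoint clopen sets, each mapped homeomorphically onto $X$ by $\sigma$. Moreover $\sigma^i(x)=\sigma^j(x')$ exactly when $\tau^i\pi(x)=\tau^j\pi(x')$ and $x=(\pi(x),i-j,\pi(x'))\cdot x'$. Thus $G\ltimes X=\Gamma(X,\sigma)$. By \cite[Section 3]{DKM}, each $\Lambda_k$ comes from a circle bundle $T_k$ over $X$, and its $C^*$-algebra is $\mathcal{O}_{\mathcal{H}_{T_k}}$.

So the Cuntz-Pimsner algebra of the two-fold covering $\sigma$ is a Kirchberg algebra. After the correspondence is tensored with a line bundle, the algebra is still simple, nuclear and traceless, but its $k\times k$ matrices are finite. This should be compared with the dichotomy of \cite{CT} and \cite{GHK} for untwisted local homeomorphisms of finite dimensional spaces.

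\bigskip

\noindent\textbf{Example 2} Let $H$ be any countable, exact, nonamenable group. By \cite[Theorem 6.11]{RS} it has a free, minimal, amenable action on the Cantor set whose crossed product is a Kirchberg algebra. Corollary \ref{mixed} gives an almost one-to-one extension $X$ with all these properties, together with twists over $H\ltimes X$ whose $C^*$-algebras are simple and nuclear but not $\mathcal{Z}$-stable. There are no invariant measures, so the small boundary property holds vacuously. The conclusion of Theorem \ref{zstable} therefore fails for every such $H$.

\bigskip

\noindent\textbf{Example 3} Finite generation is needed in Theorem \ref{zstable}. To see this we recast Villadsen's construction \cite{V} as a sequence of local homeomorphisms, as in \cite[Example 3]{DKM}; see also \cite{Ni}. Define inductively integers $q_n\geq2$ and spaces $M_n$ as follows. Put $Z_{n-1}=M_1\times\cdots\times M_{n-1}$, with the maximum metric, where $Z_0$ is a point. Choose $q_n$ and a map $f_n$ from the nonzero elements of $\mathbf{Z}/q_n$ onto a $1/n$-dense subset of $Z_{n-1}$. Then put $r_n=q_1\cdots q_n$ and $M_n=\mathbf{C}P^{nr_n}$.

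Let $X_n$ consist of the sequences $\zeta_m\in Z_m$ ($m\geq n$) and $\omega_m\in\mathbf{Z}/q_m$ ($m>n$) such that $\zeta_{m-1}$ is the projection of $\zeta_m$ when $\omega_m=0$ and is $f_m(\omega_m)$ otherwise. Forgetting $\zeta_{n-1}$ and $\omega_n$ is a trivial covering $X_{n-1}\to X_n$. The resulting equivalence relation $\Gamma$ on $X_0$ is that of a free action of $\bigoplus\mathbf{Z}/q_n$. Every nonempty open set contains a cylinder set in the $\omega$'s, so the action is minimal. Almost every $\omega$ has infinitely many nonzero entries and so determines $\zeta$. The action is therefore uniquely ergodic, and has the small boundary property.

The algebra $C^*(\Gamma)$ is the limit of the $M_{r_n}(C(Z_n))$. The $n$th of these commutes with the projection onto $\{\omega_{n+1}=\cdots=\omega_m=0\}$ and is finite dimensional off it. For large $m$ this projection is dominated by any given cylinder. So $C^*(\Gamma)$ has tracial rank zero, and is $\mathcal{Z}$-stable \cite{MS}.

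Now give $X_{n-1}$ the circle bundle that is trivial where $\omega_n=0$, and elsewhere is the Hopf bundle of the $M_n$-coordinate of $\zeta_n$. By \cite[Section 3]{DKM} these bundles define a twist $\Lambda$ over $\Gamma$. Apply Lemma \ref{euler} with $M=\{\omega=0\}=\prod M_n$ and $U=\{\omega_k\neq0\}$. An arrow from $M$ into $U$ whose last nonzero entry is the $n$th has $n\geq k$, and its Chern class is a generator of $H^2(M_n,\mathbf{Z})$. There are at most $r_n$ such arrows, and $kr_n\leq nr_n$. Hence $1\not\precsim1_U^{\oplus k}$, although the latter projection has trace at least $k/2$. For $k\geq3$ this violates strict comparison, so $C^*(\Gamma;\Lambda)$ is not $\mathcal{Z}$-stable \cite{R2}.

\bigskip

\noindent\textbf{Example 4} A free minimal action of $\mathbf{Z}^d$ with mean dimension zero has the small boundary property \cite{GLT}. By Theorem \ref{zstable}, all its twisted $C^*$-algebras are classified by $K$-theory and traces. For $d=1$ these are the algebras $\mathcal{O}_{\mathcal{H}_T}$ of a minimal homeomorphism, whose classifiability over finite dimensional spaces is proved in \cite{A}.

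\begin{thebibliography}{99}

\bibitem{A} M.~S. Adamo, D. Archey, M. Forough, M. Georgescu, J.~A Jeong, K. Strung and M.~G. Viola, \emph{$C^*$-algebras associated to homeomorphisms twisted by vector bundles over finite dimensional spaces}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{AD} C. Anantharaman-Delaroche, \emph{Purely infinite $C^*$-algebras arising from dynamical systems}, Bull. Soc. Math. France 125 (1997).

\bibitem{BL} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. 316 (2017).

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982).

\bibitem{BoL} C. B\"onicke and K. Li, \emph{Nuclear dimension of subhomogeneous twisted groupoid $C^*$-algebras and dynamic asymptotic dimension}, Int. Math. Res. Not. (2024).

\bibitem{CT} T.~M. Carlsen and K. Thomsen, \emph{The structure of the $C^*$-algebra of a locally injective surjection}, Ergodic Theory Dynam. Systems 32 (2012).

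\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021).

\bibitem{Cu} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981).

\bibitem{DKM} V. Deaconu, A. Kumjian and P. Muhly, \emph{Cohomology of topological graphs and Cuntz-Pimsner algebras}, J. Operator Theory 46 (2001).

\bibitem{DZ} T. Downarowicz and G. Zhang, \emph{Symbolic extensions of amenable group actions and the comparison property}, Mem. Amer. Math. Soc. 281 (2023).

\bibitem{GJKS} S. Gao, S. Jackson, E. Krohne and B. Seward, \emph{Forcing constructions and countable Borel equivalence relations}, J. Symb. Log. 87 (2022).

\bibitem{GGKN} E. Gardella, S. Geffen, J. Kranz and P. Naryshkin, \emph{Classifiability of crossed products by nonamenable groups}, J. Reine Angew. Math. 797 (2023).

\bibitem{GHK} S. Geffen, S. Hua and J. Kranz, \emph{Dynamical comparison for local homeomorphisms}, arXiv:2608.13000.

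\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).

\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GJS} G. Gong, X. Jiang and H. Su, \emph{Obstructions to $\mathcal{Z}$-stability for unital simple $C^*$-algebras}, Canad. Math. Bull. 43 (2000).

\bibitem{GLT} Y. Gutman, E. Lindenstrauss and M. Tsukamoto, \emph{Mean dimension of $\mathbf{Z}^k$-actions}, Geom. Funct. Anal. 26 (2016).

\bibitem{HO} I. Hirshberg and J. Orovitz, \emph{Tracially $\mathcal{Z}$-absorbing $C^*$-algebras}, J. Funct. Anal. 265 (2013).

\bibitem{Ke} D. Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020).

\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).

\bibitem{KeM} D. Keuppens and D. Mart\'{\i}nez, \emph{A groupoid model for R{\o}rdam's finite-infinite $C^*$-algebra}, arXiv:2610.01543.

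\bibitem{Ku} A. Kumjian, \emph{On $C^*$-diagonals}, Canad. J. Math. 38 (1986).

\bibitem{KMP} B.~K. Kwa\'sniewski, R. Meyer and A. Prasad, \emph{Type semigroups for twisted groupoids and a dichotomy for groupoid $C^*$-algebras}, arXiv:2502.17190.

\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. 115 (2000).

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal{Z}$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).

\bibitem{Na} P. Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. 406 (2022).

\bibitem{Ni} Z. Niu, \emph{Mean dimension and AH-algebras with diagonal maps}, J. Funct. Anal. 266 (2014).

\bibitem{R1} M. R{\o}rdam, \emph{A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. 191 (2003).

\bibitem{R2} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal{Z}$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

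\bibitem{RS} M. R{\o}rdam and A. Sierakowski, \emph{Purely infinite $C^*$-algebras arising from crossed products}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem{V} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. 12 (1999).

\end{thebibliography}

\end{document}
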